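\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{otherth}{Theorem}
\renewcommand{\theotherth}{\Alph{otherth}}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}

\begin{document}

\title{Bounded symbols and Carleson measures for model spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Baranov, Bessonov and Kapustin that every bounded truncated Toeplitz operator on the model space $K^2_\theta$ has a bounded symbol if and only if the inner function $\theta$ is one-component. We find sharp upper and lower bounds for the best constant, and we obtain the corresponding theorem for operators from $K^p_\theta$ to $K^q_\theta$ for all $1<q\le p<\infty$.
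\end{abstract}

\maketitle

\section{Introduction}

The systematic study of truncated Toeplitz operators was begun by Sarason \cite{Sar}. The norm of a Toeplitz operator on the Hardy space equals the supremum norm of its symbol. After compression to a model space the symbol is far from unique, and Sarason asked whether a bounded operator always has at least one bounded symbol.

Let $m$ be normalized Lebesgue measure on the circle $\T=\partial\D$, and let $\theta$ be a nonconstant inner function. For $1\le p\le\infty$, the model space is
\[
K^p_\theta=H^p\cap\theta\,\overline{zH^p}.
\]
The orthogonal projection $P_\theta$ of $L^2(\T)$ onto $K^2_\theta$ is bounded on $L^p(\T)$ for $1<p<\infty$. Let $1<q\le p<\infty$. A bounded operator $A:K^p_\theta\to K^q_\theta$ is a \emph{truncated Toeplitz operator} if there is $\varphi\in L^q(\T)$, called a \emph{symbol} of $A$, such that
\[
Af=P_\theta(\varphi f),\qquad f\in K^\infty_\theta .
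\]
Sarason's question concerns the case $p=q=2$.

The answer is positive for the Paley--Wiener space, by a theorem of Rochberg \cite{Ro}. Baranov, Chalendar, Fricain, Mashreghi and Timotin \cite{BCFMT} showed that it is negative in general, by studying operators of rank one. Baranov, Bessonov and Kapustin \cite{BBK} then proved that it is positive exactly when $K^1_{\theta^2}$ and $K^2_{\theta^2}$ have the same Carleson measures, and that this is also equivalent to a weak factorization property. Recall that $\theta$ is \emph{one-component} if
\[
\Omega_\rho=\{z\in\D:|\theta(z)|<\rho\}
\]
is connected for some $0<\rho<1$. For such functions the Carleson measures do not depend on the exponent \cite{Al} (see also \cite{Co,VT}), so bounded symbols exist. Bessonov \cite{Be} later described these operators by a discrete BMO condition. It was conjectured in \cite{BBK} that no other inner function has the bounded symbol property; see also the survey \cite{CFT}. We know of no earlier solution.

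Our first main result proves the conjecture in quantitative form. Let $\Gamma(\theta)\in[1,\infty]$ be the infimum of the constants $C$ such that every truncated Toeplitz operator $A$ on $K^2_\theta$ has a symbol with $\|\varphi\|_\infty\le C\|A\|$. Put
\[
\delta(\theta)=\sup\{t\in(0,1):\Omega_{1-t}\text{ is connected}\},
\]
with $\delta(\theta)=0$ if $\theta$ is not one-component.

\begin{theorem}\label{T1}
Every truncated Toeplitz operator on $K^2_\theta$ has a bounded symbol if and only if $\theta$ is one-component. In that case, with $\delta=\delta(\theta)$,
\begin{equation}\label{main}
\frac{c}{\delta\log(e/\delta)}\le\Gamma(\theta)\le\frac{C}{\delta},
\end{equation}
where $c,C>0$ are absolute constants. For every $0<\delta<1$, each bound is attained, up to an absolute factor, by a finite Blaschke product.
\end{theorem}

For a finite Blaschke product of degree at least two, $1-\delta(\theta)$ is the largest modulus of a critical value in $\D$. Thus \eqref{main} estimates $\Gamma(\theta)$ by the critical values alone, independently of the degree.

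When $q<p$, H\"older's inequality suggests looking for a symbol in $L^r$ with $1/r=1/q-1/p$. For Hankel forms on Bergman spaces, the analogous problem was solved by Pau and Zhao \cite{PZ}. Our second main result covers all these exponents.

\begin{theorem}\label{T2}
Let $1<q\le p<\infty$ and $1/r=1/q-1/p$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $\theta$ is one-component;
\item[(ii)] every truncated Toeplitz operator $K^p_\theta\to K^q_\theta$ has a symbol in $L^r(\T)$;
\item[(iii)] every compact truncated Toeplitz operator $K^p_\theta\to K^q_\theta$ has a symbol in $L^r(\T)$.
\end{itemize}
If they hold, then $\|A\|\asymp\inf\|\varphi\|_r$, the infimum being over the symbols of $A$.
\end{theorem}

Behind both theorems is a question about homogeneity in the exponents. Let $\mathcal C_{p,q}(\theta)$ be the class of positive Borel measures $\mu$ on $\D$ for which $K^p_\theta$ embeds continuously in $L^q(\mu)$. For $H^p$ the corresponding class depends only on $q/p$, by the Riesz factorization. Lv and Pau \cite{LP} obtained such homogeneity for embeddings into tent spaces on the ball, where that factorization is not available. It is not available in model spaces either, and here homogeneity turns out to characterize one-component functions.

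\begin{theorem}\label{T3}
\begin{itemize}
\item[(i)] If $\mathcal C_{p_2,\gamma p_2}(\theta)\subset\mathcal C_{p_1,\gamma p_1}(\theta)$ for some $1\le p_1<p_2<\infty$ and $\gamma>0$, then $\theta$ is one-component.
\item[(ii)] Let $\theta$ be one-component, $1<p<\infty$ and $0<q<p$. Then $\mu\in\mathcal C_{p,q}(\theta)$ if and only if the function $\wt\mu_\theta$ defined in \eqref{mut} belongs to $L^{p/(p-q)}(\T)$. In particular, this class depends only on $q/p$.
\end{itemize}
\end{theorem}

Aleksandrov \cite{Al} proved that $\theta$ is one-component exactly when its Carleson measures are the same for \emph{all} exponents in $(0,\infty)$, and he gave related criteria in terms of reproducing kernels. For $p_1>1$, part (i) is close to his results. The essential case is $p_1=1$. It cannot be reached by interpolation, since \cite{Al} also contains measures that are Carleson for $K^1_\theta$ and $K^2_\theta$ but for no exponent in between.

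The proof of Theorem \ref{T3}(ii) adapts the method of Lv and Pau, which builds on that of Luecking \cite{Lu}. One discretizes, factors the resulting sequence in place of the function, and averages over random sums of kernels having the factors as coefficients. For sufficiency in Theorems \ref{T1} and \ref{T2} we combine a similar discretization with the use of nonnegative elements in \cite{BBK}. For necessity we test on operators of rank one, as in \cite{BCFMT}, and we compare exponents through H\"older's inequality, a device that also appears in \cite{LP}. The endpoint needs two further ingredients, which do not come from those papers. Lemma \ref{neck} finds a point where $\theta$ contracts the hyperbolic metric although $|\theta|$ is close to $1$. Lemma \ref{test} attaches to that point a test function with small $L^1$ norm.

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for a two-sided estimate. Unless another dependence is indicated, constants depend only on the exponents. The conjugate of an exponent $p$ is $p'$, and $M$ is the Hardy--Littlewood maximal operator on $\T$.

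Section \ref{S2} contains the auxiliary results. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}, respectively.

\section{Some preliminaries}\label{S2}

\subsection{Model spaces}
For a function $f$ on $\T$, put $\wt f=\theta\bar z\bar f$. A function $f\in H^p$ belongs to $K^p_\theta$ exactly when $\wt f\in H^p$. For $\lambda\in\D$, set
\[
k_\lambda(z)=\frac{1-\overline{\theta(\lambda)}\theta(z)}{1-\bar\lambda z},
\qquad\text{so that}\qquad
\wt k_\lambda(z)=\frac{\theta(z)-\theta(\lambda)}{z-\lambda}.
\]
Then $f(\lambda)=\int f\bar k_\lambda\,dm$ for $f\in K^1_\theta$, and
\[
\|k_\lambda\|_2^2=k_\lambda(\lambda)=\frac{1-|\theta(\lambda)|^2}{1-|\lambda|^2}.
\]
We also have $\|k_\lambda\|_v\lesssim(1-|\lambda|)^{1/v-1}$ for $v>1$. Given $1<u<\infty$, $u\ne2$, choose $v>1$ with $u$ strictly between $2$ and $v$. H\"older's inequality then gives $\kappa=\kappa(u)>0$ such that
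\begin{equation}\label{hol}
\|k_\lambda\|_u\lesssim(1-|\theta(\lambda)|)^{\kappa}\,(1-|\lambda|)^{1/u-1}.
\end{equation}
This is also true for $u=2$.

Let $d\omega_\lambda=(1-|\lambda|^2)|z-\lambda|^{-2}dm$. Since $\theta$ is inner, L\"owner's lemma gives
\begin{equation}\label{low}
\int_\T \Phi\circ\theta\,d\omega_\lambda=\int_\T\Phi\,d\omega_{\theta(\lambda)},\qquad\Phi\in C(\T).
\end{equation}

The space $K^\infty_\theta$ is dense in $K^t_\theta$ for $1<t<\infty$, because $P_\theta$ maps trigonometric polynomials to bounded functions. Two functions in $L^q$ are symbols of the same operator exactly when they have the same integrals against all $f\bar g$ with $f,g\in K^\infty_\theta$. Put $\mathcal K=\bigcap_{t<\infty}K^t_\theta$. If $A:K^p_\theta\to K^q_\theta$ has the symbol $\varphi$, then approximation in $K^t_\theta$, with $t\ge\max(p,2q')$, yields
\begin{equation}\label{form}
\Big|\int_\T\varphi f\bar g\,dm\Big|\le\|A\|\,\|f\|_p\|g\|_{q'},\qquad f,g\in\mathcal K .
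\end{equation}

We need the following version of the Fej\'er--Riesz theorem, due to Dyakonov \cite{Dy}.

\begin{otherth}\label{FR}
If $F\ge0$ on $\T$ and $\bar z\theta F\in H^t$ for all $t<\infty$, then $F=|f|^2$ for some $f\in\mathcal K$.
\end{otherth}

Indeed, if $F\not\equiv0$, write $\bar z\theta F=Jf^2$ with $J$ inner and $f$ outer. Then $|f|^2=F$ and $\wt f=Jf$.

\subsection{Operators of rank one}
Let $A_\lambda f=f(\lambda)\wt k_\lambda$. Its norm from $K^p_\theta$ to $K^q_\theta$ is at most $\|k_\lambda\|_{p'}\|k_\lambda\|_q$. For $f,g\in K^\infty_\theta$,
\[
\int_\T (A_\lambda f)\,\bar g\,dm=f(\lambda)\wt g(\lambda).
\]
Now $f\wt g\in K^\infty_{\theta^2}$, and the reproducing kernel of $K^2_{\theta^2}$ is $(1+\overline{\theta(\lambda)}\theta)k_\lambda$. Hence $A_\lambda$ is a truncated Toeplitz operator, with the symbol
\[
\varphi_\lambda=\bar z\theta\,\overline{(1+\overline{\theta(\lambda)}\theta)k_\lambda},\qquad |\varphi_\lambda|\le2|k_\lambda|.
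\]
Let $\mathcal P$ be the linear span of the products $fg$ with $f,g\in K^\infty_\theta$. Every symbol $\psi$ of $A_\lambda$ satisfies
\begin{equation}\label{rep}
h(\lambda)=\int_\T\psi\,z\bar\theta\,h\,dm,\qquad h\in\mathcal P.
\end{equation}

\begin{lemma}\label{cg}
Assume condition {\rm(iii)} of Theorem \ref{T2}. Then there is a constant $C$, depending on $\theta$, such that
\[
|h(\lambda)|\le C\,\|k_\lambda\|_{p'}\|k_\lambda\|_q\,\|h\|_{r'},\qquad h\in\mathcal P,\quad\lambda\in\D.
\]
\end{lemma}

\begin{proof}
The operators $B_\lambda=A_\lambda/(\|k_\lambda\|_{p'}\|k_\lambda\|_q)$ have norm at most $1$. They have symbols that are uniformly bounded in $L^q$, since $\|k_\lambda\|_{p'}\ge|k_\lambda(0)|\ge1-|\theta(0)|$. So for each $\alpha\in\ell^1(\D)$ the sum $\sum\alpha_\lambda B_\lambda$ is a compact truncated Toeplitz operator.

Let $Z\subset L^r$ be the closed subspace of symbols of the zero operator. By (iii), assigning to $\alpha$ the symbols of this sum defines a linear map $\ell^1(\D)\to L^r/Z$. Its graph is closed, as one sees by integrating against $f\bar g$ with $f,g\in K^\infty_\theta$. Thus the $B_\lambda$ have symbols that are uniformly bounded in $L^r$, and \eqref{rep} gives the estimate.
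\end{proof}

\subsection{Level sets and Whitney arcs}\label{whit}

\begin{lemma}\label{comp}
Each $\Omega_\rho$ is nonempty, and $\inf_U|\theta|=0$ for each of its components $U$. Consequently, if $\Omega_\rho$ is connected, so is $\Omega_{\rho_1}$ for $\rho<\rho_1<1$.
\end{lemma}

\begin{proof}
An inner function that is bounded away from zero is constant, so $\Omega_\rho\neq\emptyset$. Suppose $\inf_U|\theta|>0$. The function equal to $\log(\rho/|\theta|)$ on $U$ and to $0$ elsewhere is bounded and subharmonic in $\D$, with radial limits $0$ almost everywhere. It is therefore nonpositive, a contradiction. For the last assertion, note that every component of $\Omega_{\rho_1}$ meets $\Omega_\rho$.
\end{proof}

We use a classical estimate of harmonic measure; see \cite{FRW} for its sharp form.

\begin{otherth}\label{HM}
There is an absolute constant $c>0$ such that, for every continuum $E\subset\D\setminus\{0\}$, the harmonic measure of $E$ in $\D\setminus E$, evaluated at $0$, is at least $c\operatorname{diam}E$.
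\end{otherth}

\emph{In the rest of this subsection we assume that $1/2\le\rho<1$, and that $\Omega_\rho$ is connected and contains $0$.} Whitney decompositions relative to level sets are a standard tool in this subject \cite{Al,VT}. We give the details because we need absolute constants.

Let $d(\zeta)=\operatorname{dist}(\zeta,\Omega_\rho)\le1$ for $\zeta\in\T$. For a half-open dyadic arc $I$ with midpoint $\zeta_I$, write $|I|=m(I)$ and
\[
\lambda_I=(1-|I|)\zeta_I,\qquad S(I)=\{t\zeta:\zeta\in I,\ 1-|I|\le t<1\}.
\]
Let $\mathcal W$ consist of the maximal dyadic arcs with $\inf_Id\ge32|I|$. They partition $\{d>0\}$. Let $\mathcal T$ consist of the dyadic arcs that are not strictly contained in an arc of $\mathcal W$. Since $d$ is $1$-Lipschitz, maximality gives
\begin{equation}\label{wh}
\sup_Id\le77|I|,\qquad I\in\mathcal T.
\end{equation}
For $I\in\mathcal T$, define
\[
e_I=\frac{|I|}{1-|\theta(\lambda_I)|}\,k_{\lambda_I}\in K^\infty_\theta .
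\]

\begin{lemma}\label{ker}
The arcs of $\mathcal W$ cover almost all of $\T$. For $I\in\mathcal T$, we have $|e_I|\ge1/6$ on $S(I)$ and almost everywhere on $I$, and $\|e_I\|_2^2\lesssim|I|/(1-\rho)$. Moreover, for $1<u<\infty$ and any scalars $\alpha_I$,
\begin{equation}\label{FS}
\Big\|\Big(\sum_{I\in\mathcal T}|\alpha_Ie_I|^2\Big)^{1/2}\Big\|_u\lesssim\frac1{1-\rho}\Big\|\Big(\sum_{I\in\mathcal T}|\alpha_I|^2\chi_I\Big)^{1/2}\Big\|_u .
\end{equation}
\end{lemma}

\begin{proof}
We first show that if $\lambda=(1-\ell)\zeta$, with $0<\ell\le1$ and $d(\zeta)\le77\ell$, then
\begin{equation}\label{lb}
1-|\theta(\lambda)|\gtrsim1-\rho .
\end{equation}
For $\ell\ge1/200$ this follows from $|\theta(0)|<\rho$ and the Schwarz--Pick lemma. Otherwise, take $w\in\Omega_\rho$ with $|w-\zeta|<78\ell$, so that $|w|>1/2$. Join $0$ to $w$ by an arc $E\subset\Omega_\rho$; we may assume $\lambda\notin E$. With $b_\lambda(z)=(z-\lambda)/(1-\bar\lambda z)$,
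\[
\operatorname{diam}b_\lambda(E)\ge|b_\lambda(w)-b_\lambda(0)|=\frac{|w|(1-|\lambda|^2)}{|1-\bar\lambda w|}\ge\frac1{158}.
\]
Theorem \ref{HM} and the two constants theorem give $|\theta(\lambda)|\le\rho^{c_1}$ for an absolute $c_1\in(0,1)$. This proves \eqref{lb}.

If $d(\zeta)=0$, then \eqref{lb} holds along the whole radius ending at $\zeta$. As $\theta$ is inner, such points form a null set.

On the closure of $S(I)$ we have $|1-\bar\lambda_Iz|\le6|I|$, which gives the lower bound for $e_I$. By \eqref{wh}, the estimate \eqref{lb} applies to $\lambda_I$. Hence
\[
\|e_I\|_2^2\le\frac{2|I|}{1-|\theta(\lambda_I)|}\lesssim\frac{|I|}{1-\rho},
\qquad
|e_I(\zeta)|\lesssim\frac{|I|}{(1-\rho)|\zeta-\lambda_I|}\lesssim\frac{M\chi_I(\zeta)}{1-\rho}.
\]
Now \eqref{FS} follows from the Fefferman--Stein theorem \cite{FS} that $M$ is bounded on $L^u(\T;\ell^2)$.
\end{proof}

\begin{lemma}\label{samp}
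If $1\le t<\infty$ and $h\in K^t_{\theta^2}$, then
\[
\sum_{I\in\mathcal W}|I|\sup_{S(I)}|h|^t\lesssim\|h\|_t^t .
\]
\end{lemma}

\begin{proof}
Put $h_1=\theta^2\bar z\bar h\in H^t$. For $I\in\mathcal W$, let $D_I$ be the Euclidean disc of center $\zeta_I$ and radius $10|I|\le5/16$. It misses $\Omega_\rho$, so $|\theta|\ge1/2$ on $D_I\cap\D$.

Define $F=h/\theta^2$ on $D_I\cap\D$, and $F(z)=z^{-1}\overline{h_1(1/\bar z)}$ on $D_I\setminus\overline\D$. The two pieces converge radially, in $L^1$ of compact subarcs, to the same boundary function. By Morera's theorem, $F$ is analytic in $D_I$. The box $S(I)$ lies in the concentric disc of half the radius, and reflection in $\T$ maps $D_I\setminus\overline\D$ into $D_I\cap\D$. Subharmonicity therefore gives
\[
|I|\sup_{S(I)}|h|^t\lesssim\frac1{|I|}\int_{D_I\cap\D}\big(|h|^t+|h_1|^t\big)\,dA
\lesssim\int_{J_I}\big((h^+)^t+(h_1^+)^t\big)\,dm .
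\]
Here $J_I$ is the radial projection of $D_I$ onto $\T$, and $h^+$ is the radial maximal function.

Points of $J_I$ are within $11|I|$ of $\zeta_I$, so $21|I|\le d\le88|I|$ on $J_I$. Thus these arcs have bounded overlap. Summing over $I$ and using $\|h^+\|_t\lesssim\|h\|_t$, valid on $H^t$, completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

\subsection{Sufficiency}
Let $\mathcal Y$ be the space of $F\in L^\infty(\T)$ such that both $\bar z\theta F$ and $\bar z\theta\bar F$ are in $H^\infty$. It is closed under complex conjugation. It contains $f\bar g$ for $f,g\in K^\infty_\theta$, since $\bar z\theta f\bar g=f\wt g$.

\begin{proposition}\label{maj}
Let $\rho$ be as in Subsection \ref{whit}. Every real $F\in\mathcal Y$ can be written as $F=|f_+|^2-|f_-|^2$, with $f_\pm\in\mathcal K$ and
\[
\|f_\pm\|_2^2\lesssim\frac{\|F\|_1}{1-\rho},\qquad
\|f_\pm\|_{2s}^2\lesssim\frac{\|F\|_s}{(1-\rho)^2}\quad(1\le s<\infty).
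\]
\end{proposition}

\begin{proof}
The function $h=\bar z\theta F$ belongs to $K^\infty_{\theta^2}$. For $I\in\mathcal W$, put $c_I=\sup_{S(I)}|h|$. Then $|F|\le c_I$ almost everywhere on $I$, and Lemma \ref{samp} gives
\begin{equation}\label{cI}
\Big\|\sum_{I\in\mathcal W}c_I\chi_I\Big\|_t\lesssim\|F\|_t,\qquad1\le t<\infty .
\end{equation}
Factor $c_I=\sqrt{c_I}\cdot\sqrt{c_I}$, and let $\varepsilon_I$ be independent random signs. The mean square of the random kernel sum $6\sum\varepsilon_I\sqrt{c_I}\,e_I$ is
\[
G=36\sum_{I\in\mathcal W}c_I|e_I|^2 .
\]
By Lemma \ref{ker} and \eqref{cI}, we have $G\ge|F|$ almost everywhere, and
\[
\|G\|_1\lesssim\frac{\|F\|_1}{1-\rho},\qquad\|G\|_t\lesssim\frac{\|F\|_t}{(1-\rho)^2}\quad(1\le t<\infty).
\]
The series thus converges in every $L^t$ with $t<\infty$, and so $\bar z\theta G=36\sum c_Ie_I\wt e_I\in H^t$. Theorem \ref{FR} provides $f_\pm\in\mathcal K$ with $|f_\pm|^2=(G\pm F)/2\le G$.
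\end{proof}

Suppose that $\delta=\delta(\theta)>0$, and set $\rho=1-\delta/2$. By Lemma \ref{comp}, $\Omega_\rho$ is connected.

We may assume that $0\in\Omega_\rho$. Indeed, if $b$ is an automorphism of $\D$, the unitary map $Uf=(f\circ b)\sqrt{b'}$ takes $K^2_\theta$ onto $K^2_{\theta\circ b}$, preserves boundedness of functions, and satisfies
\[
\int_\T\varphi f\bar g\,dm=\int_\T(\varphi\circ b)\,Uf\,\overline{Ug}\,dm .
\]
Hence $\Gamma(\theta\circ b)=\Gamma(\theta)$, and clearly $\delta(\theta\circ b)=\delta(\theta)$.

Let $A$ be a truncated Toeplitz operator on $K^2_\theta$ with symbol $\varphi$. Apply Proposition \ref{maj} and \eqref{form} to the real and imaginary parts of $F\in\mathcal Y$. We get
\[
\Big|\int_\T\varphi F\,dm\Big|\lesssim\frac{\|A\|}{\delta}\,\|F\|_1 .
\]
By the Hahn--Banach theorem, there is $\psi\in L^\infty$ with $\|\psi\|_\infty\lesssim\|A\|/\delta$ and $\int\psi F\,dm=\int\varphi F\,dm$ for all $F\in\mathcal Y$. Then $\psi$ is a symbol of $A$. This proves the upper bound in \eqref{main}.

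\subsection{Necessity}
We write
\[
\theta^\#(\lambda)=\frac{(1-|\lambda|^2)\,|\theta'(\lambda)|}{1-|\theta(\lambda)|^2}=\frac{|\theta'(\lambda)|}{\|k_\lambda\|_2^2}\le1
\]
for the hyperbolic derivative of $\theta$.

\begin{lemma}\label{neck}
If $\Omega_\rho$ is not connected, there is $\lambda\in\D$ with $|\theta(\lambda)|\ge\rho$ and $\theta^\#(\lambda)^2\le1/2$.
\end{lemma}

\begin{proof}
Join two points in different components of $\Omega_\rho$ by a hyperbolic geodesic segment. The maximum of $|\theta|$ on this segment is at least $\rho$, so it is attained at an interior point $\lambda$. After precomposing $\theta$ with an automorphism and multiplying by a unimodular constant, we may assume that $\lambda=0$, that the segment is real, and that $a=\theta(0)>0$.

The function $H=(1-\theta)/(1+\theta)$ has positive real part. For small real $x$,
\[
\operatorname{Re}H(x)=\frac{1-|\theta(x)|^2}{|1+\theta(x)|^2}\ge\frac{1-|\theta(x)|}{1+|\theta(x)|}\ge\frac{1-a}{1+a}=H(0).
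\]
By the Herglotz theorem, there is a probability measure $\nu$ on $\T$ with
\[
\frac{H(z)}{H(0)}=1+2\sum_{n\ge1}c_nz^n,\qquad c_n=\int_\T\bar\zeta^{\,n}\,d\nu(\zeta).
\]
The local minimum at $x=0$ forces $\operatorname{Re}c_1=0$ and $\operatorname{Re}c_2\ge0$. Also $|c_1|=|\theta'(0)|/(1-a^2)=\theta^\#(0)$. Therefore
\[
\theta^\#(0)^2=\Big(\int_\T\operatorname{Im}\zeta\,d\nu\Big)^2\le\int_\T(\operatorname{Im}\zeta)^2\,d\nu=\frac{1-\operatorname{Re}c_2}{2}\le\frac12 .\qedhere
\]
\end{proof}

\begin{lemma}\label{test}
Suppose that $\theta^\#(\lambda)^2\le1/2$, and put $\eta=1-|\theta(\lambda)|$. There is a nonzero $g\in K^\infty_\theta\cap\mathcal P$ with
\[
|g(\lambda)|\gtrsim\frac{\|g\|_1}{(1-|\lambda|^2)\log(e/\eta)} .
\]
\end{lemma}

\begin{proof}
Let $a=\theta(\lambda)$, and define
\[
u=k_\lambda-\frac{\overline{\theta'(\lambda)}}{\|k_\lambda\|_2^2}\,\wt k_\lambda,\qquad g(z)=\frac{u(z)}{1-\bar\lambda z}.
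\]
Then $u\in K^\infty_\theta$. Since $\wt k_\lambda(\lambda)=\theta'(\lambda)$, we have
\[
\wt u(\lambda)=0,\qquad u(\lambda)=\|k_\lambda\|_2^2\big(1-\theta^\#(\lambda)^2\big)\ge\tfrac12\|k_\lambda\|_2^2 .
\]
The first identity shows that $\wt g=z\wt u/(z-\lambda)$ and $\wt{b_\lambda u}=\wt u/b_\lambda$ belong to $H^\infty$. So $g$ and $b_\lambda u$ are in $K^\infty_\theta$. Moreover $g\in\mathcal P$, because
\[
(1-|a|^2)\,g=(1-\bar a\theta)\,g+\bar a(\theta-a)\,g=u\,k_\lambda+\bar a\,(b_\lambda u)\,\wt k_\lambda .
\]
On $\T$ we have $|u|\le2|k_\lambda|$, that is, $|g|\le2|\theta-a|\,|z-\lambda|^{-2}$. By \eqref{low},
\[
\|g\|_1\le\frac{2}{1-|\lambda|^2}\int_\T|z-a|\,d\omega_a
=2\|k_\lambda\|_2^2\int_\T\frac{dm}{|z-a|}\lesssim\|k_\lambda\|_2^2\log\frac e\eta .
\]
Since $g(\lambda)=u(\lambda)/(1-|\lambda|^2)$, the result follows.
\end{proof}

Let $\delta(\theta)<t<1$. Then $\Omega_{1-t}$ is not connected, and Lemma \ref{neck} gives $\lambda$ with $\eta=1-|\theta(\lambda)|\le t$ and $\theta^\#(\lambda)^2\le1/2$. Take $g$ from Lemma \ref{test}. By \eqref{rep},
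\begin{equation}\label{key}
\frac{1}{t\log(e/t)}\le\frac1{\eta\log(e/\eta)}\lesssim\frac{|g(\lambda)|}{\|k_\lambda\|_2^2\,\|g\|_1}\le\frac{\|\psi\|_\infty}{\|A_\lambda\|}
\end{equation}
for every bounded symbol $\psi$ of $A_\lambda:K^2_\theta\to K^2_\theta$.

If $0<\delta(\theta)<1$, letting $t$ decrease to $\delta(\theta)$ gives the lower bound in \eqref{main}. That bound is trivial for $\delta(\theta)=1$.

If $\delta(\theta)=0$, then $t$ may be arbitrarily small, and \eqref{key} shows that the conclusion of Lemma \ref{cg} fails for $p=q=2$. Hence some compact truncated Toeplitz operator on $K^2_\theta$ has no bounded symbol.

\subsection{Sharpness}
Fix $0<\delta<1$, put $a=1-\delta$, and consider
\[
\theta_n(z)=\frac{z^n+a}{1+az^n},\qquad w_n=\frac{1-a^2}{|1+az^n|^2},\qquad n\ge2 .
\]
The set $\{|\theta_n|<\rho\}$ is connected exactly when $\rho>a$, so $\delta(\theta_n)=\delta$. The space $K^2_{\theta_n}$ consists of the functions $Q/(1+az^n)$, where $Q$ is a polynomial of degree less than $n$. Such a function has squared norm $\|Q\|_2^2/(1-a^2)$.

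Let $T$ range over the nonzero trigonometric polynomials of degree less than $n$. A truncated Toeplitz operator $A$ on $K^2_{\theta_n}$ with symbol $\varphi$ corresponds to the functional $\Lambda(T)=\int\varphi Tw_n\,dm$, and every linear functional occurs. We have
\[
\|A\|=\sup_{Q_1,Q_2}\frac{|\Lambda(Q_1\overline{Q_2})|}{\|Q_1\|_2\|Q_2\|_2}\asymp\sup_T\frac{|\Lambda(T)|}{\|T\|_1},
\]
where we used the upper bound in \eqref{main} for $z^n$, noting that $\delta(z^n)=1$. The least supremum norm of a symbol of $A$ is $\sup_T|\Lambda(T)|/\|Tw_n\|_1$. By duality,
\begin{equation}\label{ex}
\Gamma(\theta_n)\asymp\sup_T\frac{\|T\|_1}{\|Tw_n\|_1}.
\end{equation}

Let $n=2$ and $0<t\le1$. Lagrange interpolation of $zT$ at the points $ie^{it}$, $ie^{-it}$, $-ie^{it}$ shows that the sum of the values of $|T|$ there is $\gtrsim t\|T\|_\infty$. At these points $w_2\gtrsim\delta/(\delta^2+t^2)$. Thus
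\[
\|Tw_2\|_1\gtrsim\|T\|_\infty\int_0^1\frac{\delta t\,dt}{\delta^2+t^2}\gtrsim\delta\log(e/\delta)\,\|T\|_1 ,
\]
and $\theta_2$ attains the lower bound in \eqref{main}.

Now let $n\ge1/\delta$ be even, choose $\xi$ with $\xi^n=-1$, and take
\[
T=\bar z^{\,n-1}\,\frac{(1+z^n)^2}{z^2-\xi^2}.
\]
Then $\|T\|_1\gtrsim\log(en)$. On $\T$ we have $|1+z^n|/|1+az^n|\le\min(2,\,n|z^2-\xi^2|/\delta)$, so
\[
\|Tw_n\|_1\lesssim\delta\log(en/\delta)\lesssim\delta\log(en).
\]
By \eqref{ex}, $\Gamma(\theta_n)\gtrsim1/\delta$. This completes the proof of Theorem \ref{T1}.

\section{Proof of Theorem \ref{T2}}\label{S4}

Put $s=r'$, so that $1/s=1/p+1/q'$. The implication (ii)$\Rightarrow$(iii) is trivial. If $\varphi\in L^r$ is a symbol of $A$, H\"older's inequality gives $\|A\|\lesssim\|\varphi\|_r$.

\subsection{Sufficiency}
Let $\theta$ be one-component. By Lemma \ref{comp}, we can fix $\rho$ as in Subsection \ref{whit}. Let $A:K^p_\theta\to K^q_\theta$ have the symbol $\varphi$.

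Since $f\bar g=\wt g\,\overline{\wt f}$, the estimate \eqref{form} also holds with $p$ and $q'$ interchanged. Hence the form
\[
(u,v)\longmapsto\int_\T\varphi\,P_\theta u\,\overline{P_\theta v}\,dm,
\]
defined on simple functions, has norm $\lesssim\|A\|$ on both $L^p\times L^{q'}$ and $L^{q'}\times L^p$. By the Riesz--Thorin theorem, the same holds on $L^{2s}\times L^{2s}$. Approximating in $L^t$ for large $t$, we obtain
\[
\Big|\int_\T\varphi|f|^2\,dm\Big|\lesssim\|A\|\,\|f\|_{2s}^2,\qquad f\in\mathcal K .
\]
Proposition \ref{maj} now gives
\[
\Big|\int_\T\varphi F\,dm\Big|\lesssim(1-\rho)^{-2}\|A\|\,\|F\|_s,\qquad F\in\mathcal Y.
\]
The Hahn--Banach theorem yields a symbol $\psi$ with $\|\psi\|_r\lesssim(1-\rho)^{-2}\|A\|$. This proves (ii) and the norm equivalence.

\subsection{Necessity: the case $q=p$}
Assume (iii), and suppose that $\theta$ is not one-component. By Lemma \ref{neck}, there are points $\lambda$ with $\theta^\#(\lambda)^2\le1/2$ and with $\eta=1-|\theta(\lambda)|$ arbitrarily small. Apply Lemma \ref{cg} to the function of Lemma \ref{test}, and use \eqref{hol}. For some fixed $\kappa>0$ we get
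\[
\frac1{(1-|\lambda|)\log(e/\eta)}\le C\,\|k_\lambda\|_{p'}\|k_\lambda\|_p\le C'\frac{\eta^\kappa}{1-|\lambda|},
\]
which is impossible as $\eta\to0$.

\subsection{Necessity: the case $q<p$}
Here we need the exact power of $\eta$ in \eqref{hol}. It is available at suitably chosen points.

\begin{lemma}\label{rad}
Suppose that $\theta$ is not one-component. Let $0<\eta<1/2$, and let $\mathcal U\subset(1,\infty)$ be finite. There is $\lambda\in\D$ with $|\theta(\lambda)|=1-\eta$ and
\[
\|k_\lambda\|_u\le C_u\,\eta^{1/u}(1-|\lambda|)^{1/u-1},\qquad u\in\mathcal U,
\]
where $C_u$ depends only on $u$.
\end{lemma}

\begin{proof}
Take $R=2^N$, $N\ge1$, with $R^{1-u}\le\eta$ for all $u\in\mathcal U$. Then take $0<\tau<\min(\eta/R^2,1-|\theta(0)|)$. The set $\Omega_{1-\tau}$ contains $0$ and is not connected. By Lemma \ref{comp}, a component not containing $0$ has a point $w=|w|\zeta$ with $|\theta(w)|<1/2$.

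Write $a(t)=\theta((1-t)\zeta)$. There is $t_0\in(1-|w|,1)$ with $|a(t_0)|\ge1-\tau$. Let $y$ be the largest $t<t_0$ with $|a(t)|=1-\eta$, and set $\lambda=(1-y)\zeta$. Then $1-|a(t)|\le\eta$ on $[y,t_0]$.

The Schwarz--Pick lemma gives $|a'(t)|\le2(1-|a(t)|)/t$. It follows that $\eta/\tau\le(t_0/y)^2$, so $t_0\ge Ry$. It also follows that
\[
|a(t)-a(y)|\le2\eta\log(t/y),\qquad y\le t\le Ry .
\]
For $u>1$ and $c\in\D$, we have $\int|z-c|^u\,d\omega_c\lesssim1-|c|$. Therefore \eqref{low} gives, for $t=2^jy$ with $0\le j\le N$,
\[
\int_{|z-\zeta|\le t}|\theta-a(y)|^u\,dm\lesssim t\int_\T|z-a(y)|^u\,d\omega_{a(t)}\lesssim t\,\eta\,(1+j)^u .
\]
On $\T$ we have $|k_\lambda|=|\theta-a(y)|/|z-\lambda|$ and $|z-\lambda|\gtrsim y+|z-\zeta|$. Hence
\[
\|k_\lambda\|_u^u\lesssim\sum_{j=0}^N(2^jy)^{1-u}\eta\,(1+j)^u+(Ry)^{1-u}\lesssim\eta\,y^{1-u}.\qedhere
\]
\end{proof}

Assume (iii), and suppose that $\theta$ is not one-component. Now $s>1$. Take $\lambda$ from Lemma \ref{rad} with $\mathcal U=\{p',q,s\}$, and put $y=1-|\lambda|$. The function $h=k_0k_\lambda\in\mathcal P$ satisfies
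\[
|h(\lambda)|\ge(1-|\theta(0)|)\,\frac{\eta}{2y},\qquad\|h\|_s\le2\|k_\lambda\|_s .
\]
Since $1/p'+1/q+1/s=2$, Lemma \ref{cg} gives
\[
\frac\eta y\le C\,\|k_\lambda\|_{p'}\|k_\lambda\|_q\|k_\lambda\|_s\le C'\,\frac{\eta^2}{y},
\]
with $C'$ independent of $\eta$. This is false for small $\eta$, and Theorem \ref{T2} is proved.

\section{Proof of Theorem \ref{T3}}\label{S5}

\subsection{Part (i)}
Let $N_p(\lambda)=\sup\{|f(\lambda)|^p:f\in K^p_\theta,\ \|f\|_p\le1\}$. Suppose that $\theta$ is not one-component. We claim that $N_{p_1}/N_{p_2}$ is unbounded on $\D$. Note that $N_{p_2}(\lambda)\le\|k_\lambda\|_{p_2'}^{p_2}$, and write $y=1-|\lambda|$ and $\eta=1-|\theta(\lambda)|$.

If $p_1=1$, we use the points given by Lemma \ref{neck}. By Lemma \ref{test} and \eqref{hol},
\[
N_1(\lambda)\gtrsim\frac1{y\log(e/\eta)},\qquad N_{p_2}(\lambda)\lesssim\frac{\eta^{\kappa p_2}}y .
\]
If $p_1>1$, we use Lemma \ref{rad} with $\mathcal U=\{p_1,p_2'\}$, which gives
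\[
N_{p_1}(\lambda)\ge\Big(\frac{\|k_\lambda\|_2^2}{\|k_\lambda\|_{p_1}}\Big)^{p_1}\gtrsim\frac{\eta^{p_1-1}}y,\qquad N_{p_2}(\lambda)\lesssim\frac{\eta^{p_2-1}}y .
\]
In both cases $\eta$ may be arbitrarily small, so the claim holds.

Choose $\lambda_n$ with $N_{p_1}(\lambda_n)^\gamma\ge4^nN_{p_2}(\lambda_n)^\gamma$. The measure with mass $2^{-n}N_{p_2}(\lambda_n)^{-\gamma}$ at $\lambda_n$, $n\ge1$, belongs to $\mathcal C_{p_2,\gamma p_2}(\theta)$ but not to $\mathcal C_{p_1,\gamma p_1}(\theta)$. This proves (i).

\subsection{Part (ii): sufficiency}
Fix $\rho$ as in Subsection \ref{whit}. From now on, constants may depend on $\rho$. For $I\in\mathcal W$, put $W_I=S(I)$. For the other $I\in\mathcal T$, put
\[
W_I=\{t\zeta:\zeta\in I,\ 1-|I|\le t<1-|I|/2\}.
\]
These sets partition $\D$. Define
\begin{equation}\label{mut}
\wt\mu_\theta=\sum_{I\in\mathcal T}\frac{\mu(W_I)}{|I|}\,\chi_I .
\end{equation}
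For $f\in K^p_\theta$, let $f^\circ=\sup_{I\in\mathcal T}\big(\sup_{W_I}|f|\big)\chi_I$. The arcs in $\mathcal T\setminus\mathcal W$ are controlled by the nontangential maximal function of $f$. Those in $\mathcal W$ are controlled by Lemma \ref{samp}, since $K^p_\theta\subset K^p_{\theta^2}$. Hence $\|f^\circ\|_p\lesssim\|f\|_p$, and
\[
\int_\D|f|^q\,d\mu\le\int_\T(f^\circ)^q\,\wt\mu_\theta\,dm\lesssim\|f\|_p^q\,\|\wt\mu_\theta\|_{p/(p-q)} .
\]

\subsection{Part (ii): necessity}
Let the embedding have norm $L$. Take a nonzero $\Phi\ge0$ in $L^{p/q}(\T)$, and let $\Phi_I$ be its mean on $I$. Let $\mathcal F\subset\mathcal T$ be the smallest family that contains $\T$ and, with each $J$, the maximal arcs $I\in\mathcal T$ such that $I\subset J$ and $\Phi_I>2\Phi_J$. Put $\alpha_J=\Phi_J^{1/q}$. The means grow geometrically along chains in $\mathcal F$, so
\begin{equation}\label{stop}
\Big(\sum_{J\in\mathcal F}\alpha_J^2\chi_J\Big)^{1/2}\lesssim(M\Phi)^{1/q}.
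\end{equation}
If $J$ is the smallest arc of $\mathcal F$ containing $I\in\mathcal T$, then $\Phi_I\le2\alpha_J^q$ and $W_I\subset S(J)$. By Lemma \ref{ker},
\[
\int_\T\Phi\,\wt\mu_\theta\,dm=\sum_{I\in\mathcal T}\Phi_I\,\mu(W_I)\lesssim\int_\D\Big(\sum_{J\in\mathcal F}|\alpha_Je_J|^2\Big)^{q/2}d\mu .
\]
Apply the embedding to the finite partial sums of $\sum_J\varepsilon_J\alpha_Je_J$, and average over the signs. Khintchine's inequality on both sides, with Jensen's inequality on the right, bounds the last integral by a constant times
\[
L^q\,\Big\|\Big(\sum_{J\in\mathcal F}|\alpha_Je_J|^2\Big)^{1/2}\Big\|_p^q\lesssim L^q\,\|M\Phi\|_{p/q}\lesssim L^q\,\|\Phi\|_{p/q},
\]
where we used \eqref{FS} and \eqref{stop}. By duality, $\|\wt\mu_\theta\|_{p/(p-q)}\lesssim L^q$. This finishes the proof of Theorem \ref{T3}.

\end{document}
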